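\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\ZZ{{\mathbf Z}}
\def\id{\mathrm{id}}
\def\Re{\operatorname{Re}}

\begin{document}

\title[Forests and resurgence]{The forest formula and the resurgence conjecture of Kontsevich and Soibelman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stability data on the Lie algebra of vector fields on a torus attach a formal transformation to each sector of the complex plane. When these transformations converge, they glue a nonlinear bundle over a small disc. Kontsevich and Soibelman conjectured that the Taylor series of its holomorphic sections are resurgent.

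We prove this conjecture. The transformations form a group with a right-handed Hopf algebra of coordinates, and the preLie forest formula bounds all their Birkhoff factors at once. We also locate and describe the singularities on all sheets, and prove Borel summability even where the Stokes rays are dense. Finally, we show that stability data subject to no growth condition are still realized by resurgent series.
\end{abstract}

\maketitle

\section*{Introduction}

The Stokes phenomenon of a divergent series has two descriptions. In the Borel plane it is given by the singularities of the Borel transform, and the series is resurgent, in the sense of \'Ecalle \cite{Ec}, when this transform can be continued endlessly. In the plane of the original variable $t$ it is given by exponentially small transition maps between functions defined on sectors. Laplace integrals lead from the first description to the second. In the other direction, the Ramis--Sibuya theorem \cite{LR} shows that the Borel transform converges near the origin, but says nothing of its remote sheets.

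Wall-crossing formulas \cite{KS1} supply data of the second kind. M. Kontsevich and Y. Soibelman \cite{KS2} introduced the class of \emph{analytic} stability data on the Lie algebra of vector fields on a torus. They used such data to glue a bundle over a small $t$-disc, formally trivialized at $t=0$, and conjectured that \emph{the Taylor series of every holomorphic section is resurgent}. The conjecture is meant to give a common explanation for the resurgence of exponential integrals, WKB expansions and perturbative series in quantum field theory.

It is checked on several examples in \cite{KS2}. When all exponents are multiples of a single one, the question belongs to the classical theory of \'Ecalle, Voronin, Martinet and Ramis \cite{Ec,Ma}. For finite uncoupled BPS structures there are explicit solutions in terms of gamma functions \cite{Br}. We know of no proof in general, and F. Fauvet, F. Menous and D. Sauzin \cite{FMS} recently listed the conjecture among the problems that tree expansions should be able to reach. The difficulty is that no differential equation is available, that the Stokes rays may be dense, and that the sums of exponents may be dense in the plane.

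This article proves the conjecture (Theorem \ref{main}). We start from the idea of F. Menous and F. Patras \cite{MP} that in a right-handed Hopf algebra the Bogoliubov recursion is solved by a sum in which each tree occurs once. Applied to wall-crossing, it bounds the transformations of \emph{all} sectors, single rays included, by one convergent series. This uniformity gives a Laplace representation of a section in every direction, from which the Borel transform can be assembled and continued. We also go beyond the conjecture: the series are Borel summable, and resurgent series with prescribed Stokes data exist without any analyticity assumption (Theorem \ref{arbitrary}).

Several ingredients have a history. Tree formulas for the inverse of a map go back at least to \cite{BCW}. The link between the Bogoliubov recursion and Birkhoff factorization is due to Connes and Kreimer \cite{CK}, and was studied for diffeomorphisms in \cite{Me}. Other tree expansions occur in wall-crossing in \cite{GMN}. The construction of resurgent series with given invariants is \'Ecalle's synthesis problem \cite{Ec}. Our two analytic lemmas are variants of the Cauchy--Heine and Cousin arguments of summability theory \cite{LR,Ma}.

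Section 1 recalls stability data and defines their sections. Section 2 gives the forest formula and the uniform bound. Section 3 extends sections to half-planes and describes the Borel plane. Section 4 contains the theorems and two examples, and Sections 5 and 6 contain the proofs.

Throughout, $\Gamma=\ZZ^n$ carries the $\ell^1$ norm and $\C^n$ the sup norm, so that $|\gamma\cdot u|\le\|\gamma\|\,\|u\|$. We use logarithmic coordinates $u\in\C^n$ on the torus and write $x^\gamma=e^{\gamma\cdot u}$. A \emph{ray} is a set $e^{i\vartheta}\R_{>0}$. A \emph{sector} is a union of rays, with $\vartheta$ running over an interval of length less than $\pi$. The interval may be open, closed, half-open or reduced to a point.

\section{Stability data and their sections}

We restate the setting of \cite{KS1,KS2} in coordinates. The proofs use only the definitions given here.

\begin{definition}
Stability data consist of an additive map $Z:\Gamma\to\C$ and vectors $a_\gamma\in\C^n$, $\gamma\in\Gamma\setminus\{0\}$, such that $\|\gamma\|\le C|Z(\gamma)|$ on the support $A=\{\gamma:a_\gamma\ne0\}$, for some constant $C$.
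\end{definition}

A disc contains $Z(\gamma)$ for only finitely many $\gamma\in A$. We fix $m>0$ such that $|Z|\ge m$ on $A$.

For a sector $V$, let $M_V$ be the semigroup of nonempty sums of elements of $A\cap Z^{-1}(V)$. There is a real linear form $\deg$ with $\deg\gamma\ge\|\gamma\|$ on $M_V$: take a large multiple of $\Re(e^{-i\vartheta}Z)$, where $\vartheta$ bisects $V$. For any semigroup $M\subset\Gamma\setminus\{0\}$ with such a form, the formal maps
\begin{equation}\label{maps}
g(u)=u+\sum_{\gamma\in M}c_\gamma x^\gamma,\qquad c_\gamma\in\C^n,
\end{equation}
form a group $G_M$ under composition. We call $g$ \emph{convergent} if $\|c_\gamma\|\le C^{\|\gamma\|}$ for some $C$.

For a ray $\ell$, let $g_\ell\in G_{M_\ell}$ be the time one flow of the formal vector field $\sum_{Z(\gamma)\in\ell}x^\gamma a_\gamma\cdot\partial_u$. For a sector $V$, let $g_V\in G_{M_V}$ be the ordered composition of the $g_\ell$, $\ell\subset V$. Only finitely many rays contribute to each coefficient. The order is such that
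\begin{equation}\label{wcf}
g_{V'\sqcup V''}=g_{V''}\circ g_{V'}
\end{equation}
when $V'$ precedes $V''$ counterclockwise. Other usual conventions are obtained by changing the sign of $a$ or of $Z$.

To record whether a boundary ray belongs to a sector, we call \emph{direction} a symbol $\theta=\vartheta-$ or $\theta=\vartheta+$, placed just before or just after the angle $\vartheta$. In numerical expressions $\theta$ stands for $\vartheta$. If $V$ is the sector between two directions $\theta<\theta'$, we put $g_{\theta'\theta}=g_V$ and $g_{\theta\theta'}=g_V^{-1}$. We also put $g_{\theta\theta}=\id$. Then (\ref{wcf}) becomes
\begin{equation}\label{cocycle}
g_{\theta''\theta'}\circ g_{\theta'\theta}=g_{\theta''\theta}.
\end{equation}

\begin{definition}
The data are analytic if there are directions $\theta_1<\dots<\theta_q<\theta_{q+1}=\theta_1+2\pi$, with gaps in $(0,\pi)$, such that $g_{V_j}$ is convergent for each $j$, where $V_j$ is the sector between $\theta_j$ and $\theta_{j+1}$.
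\end{definition}

We write $w=1/t$ and, for $g$ as in (\ref{maps}),
$$g^w(u)=u+\sum_\gamma c_\gamma\,e^{-Z(\gamma)w}x^\gamma .$$
This is the conjugate of $g$ by a translation of the torus. Let $S_j$ be the part of the punctured disc $0<|t|<r$ lying between the bisectors of $V_{j-1}$ and $V_j$, slightly widened to an open set. There are no triple intersections, and there is $\beta<\pi/2$ such that $|\arg t-\theta_j|\le\beta$ on $S_j$. We put $\rho=\cos\beta$.

For analytic data, bounded $u$ and small $t\in S_j\cap S_{j+1}$, the series $g_{V_j}^{1/t}(u)$ converges and is exponentially close to $u$. The bundle of \cite{KS2} is glued from trivial bundles over the sectors by these maps. In these charts its holomorphic sections take the following form.

\begin{definition}
A section of radius $r$ through $v\in\C^n$ is a family of bounded holomorphic maps $s_j:S_j\to\C^n$, tending to $v$ as $t\to0$, such that
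$$s_{j+1}(t)=g_{V_j}^{1/t}(s_j(t))\qquad\text{on } S_j\cap S_{j+1}.$$
\end{definition}

The Taylor series of a section in the formal trivialization is the common asymptotic expansion of the $s_j$. We do not assume that this expansion exists, since that will follow from the proof.

\section{Right-handed groups and forests}

If $g$ is given by (\ref{maps}) and $h=\id+b\in G_M$, then
\begin{equation}\label{law}
g\circ h=\id+b+\sum_{\gamma\in M}c_\gamma x^\gamma\exp(\gamma\cdot b).
\end{equation}
This is affine in the coefficients of $g$. In the terminology of \cite{MP}, the Hopf algebra of coordinates on $G_M$ is right-handed.

Consider finite nonplanar rooted trees $T$ whose vertices $y$ are decorated by elements $\gamma_y\in M$. Write $|T|$ for the number of vertices, $\nu(y)$ for the sum of the decorations of $y$ and its descendants, and $\nu(T)$ for the value of $\nu$ at the root. Put
$$\lambda(T)=\frac1{|\operatorname{Aut}T|}\Big(\prod_{z\text{ child of }y}\gamma_y\cdot c_{\gamma_z}\Big)\,c_{\gamma_{\rm root}}\in\C^n,$$
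where the product runs over all edges.

\begin{proposition}\label{forest}
Let $M=M'\sqcup M''$, with both parts closed under addition. Each $g\in G_M$ is uniquely a product $g''\circ g'$ with $g'\in G_{M'}$ and $g''\in G_{M''}$. Moreover,
\begin{align*}
(g')^{-1}&=\id+\sum_{\nu(T)\in M'}(-1)^{|T|}\lambda(T)\,x^{\nu(T)},\\
g''&=\id-\sum_{\nu(T)\in M''}(-1)^{|T|}\lambda(T)\,x^{\nu(T)},
\end{align*}
where both sums are restricted to the trees with $\nu(y)\in M'$ for every vertex $y$ other than the root.
\end{proposition}

\begin{proof}
Let $\pi'$ retain the monomials with exponent in $M'$. By (\ref{law}), a map $h=\id+b\in G_{M'}$ satisfies $g\circ h\in G_{M''}$ exactly when
$$b=-\pi'\Big(\sum_\gamma c_\gamma x^\gamma\exp(\gamma\cdot b)\Big).$$
This Bogoliubov recursion has a unique solution, by induction on the degree. The exponential of a sum over trees is a sum over forests, in which a tree repeated $k$ times contributes $1/k!$. Grafting the forest on a root decorated by $\gamma$ produces the weight $\lambda$. This gives the first formula. The terms discarded by $\pi'$ give the second.
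\end{proof}

For $M'=M$ this is the antipode formula of \cite{MP} for the group $G_M$. In the Dyson--Salam expansion, each tree would be repeated once for each of its linearizations. Here those cancellations have already been performed, and we can afford to take absolute values. The splitting of $M$ then only selects some of the trees, so the bound does not depend on it.

\begin{corollary}\label{uniform}
Let the data be analytic and let $\alpha<\pi$. There is $K$ such that, for every sector $V$ of opening at most $\alpha$, we have $\|\gamma\|\le K|Z(\gamma)|$ on $M_V$, and the coefficients of both $g_V$ and $g_V^{-1}$ satisfy
$$\sum_\gamma\|c_\gamma\|\,e^{-K|Z(\gamma)|}\le1 .$$
\end{corollary}

\begin{proof}
For $g\in G_M$ put $N_k(g)=\sum\|c_\gamma\|e^{-k\deg\gamma}$. Then $g$ is convergent if and only if $N_k(g)\le1$ for some $k$. Suppose that $N_k(g)\le1$. Let $Y_p$ be the sum of $\|\lambda(T)\|e^{-(k+1)\deg\nu(T)}$ over all trees of height at most $p$, with $Y_0=0$. Removing the root gives
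$$Y_{p+1}\le\sum_\gamma\|c_\gamma\|\,e^{-(k+1)\deg\gamma}\,e^{\|\gamma\|Y_p},$$
so $Y_p\le1$ for all $p$. By Proposition \ref{forest}, $N_{k+1}\le1$ for $g^{-1}$, $(g')^{-1}$ and $g''$. One more inversion gives $N_{k+2}(g')\le1$. Also, (\ref{law}) gives $N_{k+1}(g\circ h)\le2$ if $N_k(h)\le1$, so products of convergent maps are convergent.

If $V\subset W$ are sectors, (\ref{wcf}) shows that $g_V$ is obtained from $g_W$ by at most two such factorizations. In each, the semigroup is split according to the argument of $Z$, and both parts are closed under addition because sectors are convex. Hence
\begin{equation}\label{sub}
N_k(g_W)\le1\quad\Longrightarrow\quad N_{k+5}(g_V^{\pm1})\le1\ \text{ for all }V\subset W.
\end{equation}
For any sector $W$, the map $g_W$ is a finite product of maps $g_{W\cap V_j}$, and is therefore convergent. Finally, there are finitely many sectors $W$ such that every sector of opening at most $\alpha$ lies in one of them. Apply (\ref{sub}) to these, and use $\|\gamma\|\le\deg\gamma\le C|Z(\gamma)|$ on $M_W$.
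\end{proof}

\section{Toward the Borel plane}

Let the data be analytic, and fix $K$ for $\alpha=\beta+\pi/2$. For a sector $V$ of opening at most $\alpha$, put
$$\delta_V(w)=\inf_{z\in V}\Re(zw)/|z|.$$
If this quotient is positive on both boundary rays, its infimum is the smaller of the two boundary values.

Let $\|u\|\le B$ and $\delta=\delta_V(w)\ge K(1+B)$. Write $\gamma\in M_V$ as $\sum\gamma_i$ with $\gamma_i\in A\cap Z^{-1}(V)$, and put $\mu=\sum|Z(\gamma_i)|$. Then $\mu\ge|Z(\gamma)|$ and $\Re(Z(\gamma)w)\ge\delta\mu$, whence
\begin{equation}\label{term}
|e^{-Z(\gamma)w}x^\gamma|\le e^{-K|Z(\gamma)|}\,e^{-\mu(\delta-K(1+B))}.
\end{equation}
As $\mu\ge m$, we get, for $g=g_V^{\pm1}$,
\begin{equation}\label{small}
\|g^w(u)-u\|\le\sum_\gamma\|c_\gamma\|\sup_{\|u\|\le B}|e^{-Z(\gamma)w}x^\gamma|\le e^{-m(\delta-K(1+B))}.
\end{equation}
When $\delta\ge K(2+B)$, substituting one such series in another gives an absolutely convergent series. So (\ref{cocycle}) holds for the holomorphic maps $g^w$.

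\begin{proposition}\label{half}
Let $(s_j)$ be a section of radius $r$ through $v$. There is $\kappa_0$, depending only on the data, the chosen sectors and a bound for the $s_j$, with the following property. For each direction $\theta$ there is a holomorphic map $s_\theta$ on the half-plane
$$\Re(e^{i\theta}w)>\max(\kappa_0,1/r)$$
such that, on the common domains,
$$s_{\theta_j}(w)=s_j(1/w),\qquad s_{\theta'}(w)=g^w_{\theta'\theta}(s_\theta(w))\quad\text{if }|\theta-\theta'|\le\pi/2 .$$
Moreover $s_\theta(w)\to v$ as $\Re(e^{i\theta}w)\to\infty$, uniformly in $\theta$ and $w$.
\end{proposition}

\begin{proof}
For $w$ in the half-plane, $t=1/w$ lies in some $S_j$. Choose the angles so that $|\arg t-\theta|<\pi/2$ and $|\arg t-\theta_j|\le\beta$. The sector $V$ between $\theta$ and $\theta_j$ has opening at most $\alpha$, and $\delta_V(w)\ge\rho\Re(e^{i\theta}w)$. For $\kappa_0$ large we may thus define
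\begin{equation}\label{extend}
s_\theta(w)=g^w_{\theta\theta_j}(s_j(1/w)).
\end{equation}
By (\ref{cocycle}), this does not depend on $j$ and satisfies the stated relations. The limit follows from (\ref{small}).
\end{proof}

The remaining definitions make sense for arbitrary stability data. For $f=\sum_{k\ge0}f_kt^k$, we normalize the Borel transform as
$$\mathcal Bf=\sum_{k\ge0}f_k\frac{\zeta^{k+1}}{(k+1)!}.$$
The two usual Borel transforms are its first and second derivatives. Following \cite{Ec,CNP}, we call $f$ \emph{resurgent} if $\mathcal Bf$ converges near $0$ and if, for each $L>0$, there is a finite set such that $\mathcal Bf$ continues analytically along every path from $0$ of length less than $L$ which avoids that set after its starting point. Our finite sets will be
$$\Sigma(L)=\Big\{\sum_{i=1}^kZ(\gamma_i):\ k\ge1,\ \gamma_i\in A,\ \sum_{i=1}^k|Z(\gamma_i)|<L\Big\}.$$
The first sheet will be the slit plane
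$$\Omega=\C\setminus\bigcup_{\gamma\in A}[1,\infty)\,Z(\gamma).$$
The slits are locally finite, even when their directions are dense. So $\Omega$ is open and star-shaped, and it contains the disc $|\zeta|<m$. Each point of a ray $\ell$ is the centre of a disc which meets no slit outside $\ell$. A function $\varphi$ on $\Omega$ \emph{has boundary values} if, for all such points, it extends continuously to each of the two closed halves of a small enough disc. We write $\varphi^+$ for the value on $\ell$ from the counterclockwise side, and $\varphi^-$ for the other.

Put $\Sigma_\ell=Z(M_\ell)$, a discrete semigroup in $\ell$. Define differential operators $D_\omega$ by the formal expansion
$$\exp\Big(\sum_{Z(\gamma)\in\ell}e^{-Z(\gamma)w}x^\gamma a_\gamma\cdot\partial_u\Big)=1+\sum_{\omega\in\Sigma_\ell}e^{-\omega w}D_\omega .$$
They act on the ring $\mathcal O_v$ of germs of holomorphic functions $F(t,u)$ at $(0,v)$.

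\begin{definition}\label{realize}
A series $\tilde s\in\C^n[[t]]$ with constant term $v$ realizes the stability data if, for every $F\in\mathcal O_v$, the series $\varphi_F=\mathcal B\big(F(t,\tilde s(t))\big)$ converges near $0$, extends holomorphically to $\Omega$, has boundary values, and satisfies on every ray $\ell$
\begin{equation}\label{jump}
\varphi_F^+(\zeta)-\varphi_F^-(\zeta)=\sum_{\omega\in\Sigma_\ell,\ |\omega|<|\zeta|}\varphi^-_{D_\omega F}(\zeta-\omega).
\end{equation}
\end{definition}

This is an exponentiated form of \'Ecalle's bridge equation: it says that the Stokes automorphism of $\ell$ acts on $\tilde s$ through $g_\ell$.

\section{The resurgence theorem}

\begin{theorem}\label{main}
Let $(s_j)$ be a section through $v$ for analytic stability data, and let $F\in\mathcal O_v$.
\begin{enumerate}[\rm(i)]
\item The $s_j$ have a common asymptotic expansion $\tilde s$, and it realizes the data.
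\item The series $F(t,\tilde s(t))$ is resurgent, with the finite sets $\Sigma(L)$. If a path from $0$ of length less than $L$ meets $\Sigma(L)$, after its start, only at its endpoint $\omega$, the continuation of $\varphi_F$ has near $\omega$ the form
\begin{equation}\label{log}
h_1(\zeta)\log(\zeta-\omega)+h_2(\zeta),
\end{equation}
with $h_1,h_2$ holomorphic at $\omega$ and $h_1(\omega)=0$.
\item There are $C,\kappa$ such that $|\varphi_F(\zeta)|\le Ce^{\kappa|\zeta|}$ on $\Omega$. For every direction $\theta$ and $\Re(e^{i\theta}w)>\kappa$,
$$F(1/w,s_\theta(w))=w^2\int_0^{e^{i\theta}\infty}e^{-\zeta w}\varphi_F(\zeta)\,d\zeta,$$
where boundary values are taken on the side indicated by $\theta$.
\end{enumerate}
\end{theorem}

The conjecture of Kontsevich and Soibelman is the first assertion of (ii), for $F=x^\gamma$ or its logarithm $\gamma\cdot u$. Differentiating (\ref{log}) twice gives a simple pole plus a logarithmic term, so the series are simple resurgent series in \'Ecalle's sense.

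Analyticity is needed to glue the bundle. It is not needed to produce resurgent series.

\begin{theorem}\label{arbitrary}
For arbitrary stability data and every $v\in\C^n$, there is a series $\tilde s$ with constant term $v$ which realizes the data and satisfies assertion {\rm(ii)} of Theorem \ref{main} for all $F\in\mathcal O_v$.
\end{theorem}

Before the proofs we give two examples, with $n=2$ and standard basis $e_1,e_2$. The first checks the signs. Take $A=\{(1,0)\}$, $a_{(1,0)}=e_2$ and $Z(1,0)=1$. The only nontrivial gluing map is $u\mapsto u+e^{u_1-w}e_2$, and a section through $0$ is given by
$$s_\theta(w)=\frac{e_2}{2\pi i}\int_0^{e^{i\theta}\infty}\frac{e^{-\zeta w}}{1-\zeta}\,d\zeta,\qquad \tilde s=\frac{e_2}{2\pi i}\sum_{k\ge0}k!\,t^{k+1}.$$
For $F=u_2$ we find $2\pi i\,\varphi_F=(1-\zeta)\log(1-\zeta)+\zeta$. The jump of $\varphi_F$ across $(1,\infty)$ is $\zeta-1$. This agrees with (\ref{jump}), since $D_1F=e^{u_1}$ equals $1$ on $\tilde s$.

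The second example is the Kronecker wall-crossing. Take $Z(p,p')=p+ip'$, an integer $d\ge1$, and
$$k_1(u)=u+d\log(1+e^{u_1})\,e_2,\qquad k_2(u)=u-d\log(1+e^{u_2})\,e_1.$$
There are unique data supported over the closed first quadrant $V$ such that $g_V=k_1\circ k_2$, and they are analytic. The first coefficients of $g_V$ are
$$c_{(1,0)}=de_2,\qquad c_{(0,1)}=-de_1,\qquad c_{(1,1)}=-d^2e_2.$$
Split off the real ray by Proposition \ref{forest}. Two trees contribute to $g''$ in degree $(1,1)$: the single vertex, and the root $(0,1)$ with one child $(1,0)$. They give $a_{(1,1)}=d^2(e_1-e_2)$.

For $d\ge3$, the rays produced by the complete factorization are dense in a sector \cite{GP}. Theorem \ref{main} shows that all sections are nevertheless resurgent, with singularities over Gaussian integers, and are Borel summable in every direction of irrational slope.

\section{Jumps and analytic continuation}

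We first show that the relations (\ref{jump}) alone force resurgence. We then derive the two theorems from two lemmas, which are proved in the last section.

\begin{proposition}\label{endless}
A series which realizes stability data, analytic or not, satisfies assertion {\rm(ii)} of Theorem \ref{main} for all $F\in\mathcal O_v$.
\end{proposition}

\begin{proof}
\emph{Local form.} Let $\zeta_0$ lie on a ray $\ell$. We claim that on each of the two half-discs at $\zeta_0$, every $\varphi_F$ has the form (\ref{log}) at $\zeta_0$, with $h_1=0$ if $\zeta_0\notin\Sigma_\ell$.

Rotate so that $\ell=\R_{>0}$, and use induction on the integer part of $\zeta_0/m$. The claim is clear for $\zeta_0<m$. Let $\log^\pm$ be the restrictions to the two half-discs of the branch of $\log(\zeta-\zeta_0)$ with argument in $(0,2\pi)$. On $\ell$, the difference $\log^--\log^+$ is $0$ before $\zeta_0$ and $2\pi i$ after it.

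Consider (\ref{jump}) near $\zeta_0$. By induction, the terms with $\omega<\zeta_0$ add up to $p_1\log^-+h$, with $p_1,h$ holomorphic and $p_1(\zeta_0)=0$. The term $\omega=\zeta_0$, if present, is $p_2(\log^--\log^+)$, where $p_2(\zeta)=\varphi_{D_{\zeta_0}F}(\zeta-\zeta_0)/2\pi i$ also vanishes at $\zeta_0$. If it is absent, put $p_2=0$. On the diameter we get
$$\varphi_F^++p_2\log^+=\varphi_F^-+(p_1+p_2)\log^-+h .$$
Each side is continuous on its closed half-disc and holomorphic inside. By Morera's theorem they glue to a holomorphic function, which gives the required form. If $\zeta_0\notin\Sigma_\ell$, no $\zeta_0-\omega$ lies in the semigroup $\Sigma_\ell$, so $p_1=p_2=0$. The claim follows.

Thus $\varphi_F$ has one holomorphic germ at each point of $\Omega$, and two at each point of a slit outside $\Sigma_\ell$. We call these its \emph{first branches}.

\emph{Paths.} We prove the following statement for all $F$. Let $\sigma:[0,1]\to\C$ be a rectifiable path such that
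$$\sigma(0)\in\Omega,\qquad|\sigma(0)|+\operatorname{length}(\sigma)<L,\qquad\sigma([0,1))\cap\Sigma(L)=\emptyset.$$
Then $\varphi_F$ continues along $\sigma|_{[0,1)}$ and has the form (\ref{log}) at $\sigma(1)$.

If $L\le m$, the path stays in the disc $|\zeta|<m$ and there is nothing to prove. We may therefore assume the statement for all values up to $L-m$. For $\tau<1$, call a germ at $\sigma(\tau)$ \emph{good} if it continues along $\sigma|_{[\tau,1)}$ and has the form (\ref{log}) at the end. Good germs form a vector space. First branches exist at $\sigma(\tau)$, since the elements of $\Sigma_\ell$ of modulus less than $L$ belong to $\Sigma(L)$.

Suppose that $\sigma(\tau)$ lies on a slit in $\ell$. By (\ref{jump}), the two first branches differ by a finite sum of germs $\varphi^-_{D_\omega F}(\zeta-\omega)$, with $\omega\in\Sigma_\ell$ between $0$ and $\sigma(\tau)$. For each such $\omega$ we have $|\sigma(\tau)-\omega|=|\sigma(\tau)|-|\omega|$, so
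$$|\sigma(\tau)-\omega|+\operatorname{length}(\sigma|_{[\tau,1]})<L-|\omega|\le L-m.$$
Moreover $\sigma|_{[\tau,1)}-\omega$ avoids $\Sigma(L-|\omega|)$, because $\omega+\Sigma(L-|\omega|)\subset\Sigma(L)$. Both properties persist if we add a short initial segment coming from a point of $\Omega$ on the minus side of $\ell$. By induction each germ in the sum is good. Hence one first branch at $\sigma(\tau)$ is good if and only if the other is.

For $\tau'$ close to $\tau$, some first branch at $\sigma(\tau')$ is the continuation along $\sigma$ of a first branch at $\sigma(\tau)$. So the set of $\tau$ at which the first branches are good is open and closed in $[0,1)$. It contains all $\tau$ close to $1$, by the local form at $\sigma(1)$, or by holomorphy if $\sigma(1)\in\Omega$. It therefore contains $0$, which proves the statement.

For a path from the origin, apply the statement after removing a short initial piece. If the endpoint is not in $\Sigma(L)$, prolong the path slightly to see that the continuation is regular there.
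\end{proof}

Now let the data be analytic, and fix a section through $v$ and $F\in\mathcal O_v$. By Proposition \ref{half}, there are $C,\kappa>0$, independent of $\theta$, such that
$$f_\theta(w)=w^{-2}F(1/w,s_\theta(w))$$
is holomorphic and bounded by $C|w|^{-2}$ for $\Re(e^{i\theta}w)\ge\kappa$. For $\zeta\in e^{i\theta}\R$, put
\begin{equation}\label{bromwich}
\varphi_{F,\theta}(\zeta)=\frac1{2\pi i}\int_{\Re(e^{i\theta}w)=\kappa}e^{\zeta w}f_\theta(w)\,dw,
\end{equation}
with the line oriented by $ie^{-i\theta}$. The integral converges absolutely and does not change when $\kappa$ increases. The function $\varphi_{F,\theta}$ is continuous, vanishes on $e^{i\theta}\R_{\le0}$, and is bounded by $(C/2\kappa)e^{\kappa|\zeta|}$. By Fourier inversion, its Laplace transform in the direction $\theta$ is $f_\theta$.

The first lemma shows that these functions on separate rays fit together.

\begin{lemma}\label{contour}
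Let $V$ be the sector between directions $\theta'<\theta''$, of opening $2\varepsilon\in(0,\pi/2]$. Suppose that $|Z|\ge R$ on $A\cap Z^{-1}(V)$. Then there is a continuous function on $\{\zeta\in\overline V:|\zeta|<R\cos\varepsilon\}$, holomorphic in the interior, which agrees with $\varphi_{F,\theta}$ on the ray of $\theta$ whenever $\theta'\le\theta\le\theta''$.
\end{lemma}

The second compares sections for different data. With $a=0$ it also shows that sections exist through every point.

\begin{lemma}\label{deform}
Let $(Z,a)$ and $(Z,a')$ be analytic, with $a_\gamma=a'_\gamma$ whenever $|Z(\gamma)|<R$, where $R>0$. Let $s$ be a section through $v$ for $a$. There is $C$ such that, for every small $r$, the data $a'$ have a section $s'$ of radius $r$ through $v$ with
$$\|s'_\theta(w)-s_\theta(w)\|\le Ce^{-\rho R/r}$$
for all $\theta$ and all $w$ such that $\Re(e^{i\theta}w)>1/r$.
\end{lemma}

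\begin{proof}[Proof of Theorem \ref{main}]
Let $\zeta_0\in\Omega\setminus\{0\}$. The segment $[0,\zeta_0]$ misses the locally finite set $Z(A)$. So Lemma \ref{contour} applies to a thin sector around it, with $R\cos\varepsilon>|\zeta_0|$. The $\varphi_{F,\theta}$ therefore define one holomorphic function $\varphi$ on $\Omega\setminus\{0\}$. It is bounded by $(C/2\kappa)e^{\kappa|\zeta|}$, so it extends holomorphically to $0$, where it vanishes.

For any angle $\vartheta$ and any $R$, the lemma also applies to thin enough sectors which start at $\vartheta+$ or end at $\vartheta-$. Hence $\varphi$ has the boundary values $\varphi_{F,\vartheta\pm}$.

Apply Watson's lemma to the Laplace integral of $\varphi$ in the direction $\theta_j$. It gives, on every $S_j$,
$$F(t,s_j(t))\sim\sum_{k\ge0}\varphi^{(k+1)}(0)\,t^k .$$
Taking for $F$ the coordinates of $u$ yields the common expansion $\tilde s$. For general $F$, uniqueness of asymptotic expansions yields $\varphi=\varphi_F$. This proves (iii).

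It remains to check (\ref{jump}) on the ray $\ell$ of angle $\vartheta$. Substitute the series $g_\ell^w(u)-u$ in the Taylor series of $F(t,\cdot)$ at $u$. This gives
$$F(t,g^w_\ell(u))=F(t,u)+\sum_{\omega\in\Sigma_\ell}e^{-\omega w}D_\omega F(t,u).$$
By (\ref{small}) and Cauchy's inequalities, $\sum_\omega e^{-\kappa|\omega|}\sup|D_\omega F|$ is finite for large $\kappa$, the supremum being taken on a fixed small neighbourhood of $(0,v)$. Put $t=1/w$ and $u=s_{\vartheta-}(w)$, so that $g_\ell^w(u)=s_{\vartheta+}(w)$. We may integrate term by term in (\ref{bromwich}), and obtain
$$\varphi_{F,\vartheta+}(\zeta)=\varphi_{F,\vartheta-}(\zeta)+\sum_{\omega\in\Sigma_\ell}\varphi_{D_\omega F,\vartheta-}(\zeta-\omega).$$
The terms with $|\omega|\ge|\zeta|$ vanish. This proves (i), and (ii) follows from Proposition \ref{endless}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arbitrary}]
Data with finite support are analytic. Indeed, on each ray, the time one flow of $\sum y_\gamma x^\gamma a_\gamma\cdot\partial_u$ from $u=0$ is holomorphic in the parameters $y_\gamma$ near $0$. Its Taylor series converges absolutely at $y_\gamma=e^{-k\deg\gamma}$ for large $k$. So $g_\ell$ is convergent, and so are finite products of such maps.

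Fix the directions $\theta_j$. Put $R_k=km$, and let $a^{(k)}$ be the restriction of $a$ to $|Z(\gamma)|<R_k$. The data $a^{(1)}$ vanish and have the constant section $s^{(1)}=v$. Given $s^{(k)}$, Lemma \ref{deform} provides a section $s^{(k+1)}$ for $a^{(k+1)}$. Choose its radius $r_k\le1/k$ so small that, for all $\theta$ and $\Re(e^{i\theta}w)\ge2/r_k$, both sections are within $1/k$ of $v$ and
$$\|s^{(k+1)}_\theta(w)-s^{(k)}_\theta(w)\|\le2^{-k}e^{-\rho R_k/(2r_k)}.$$

Let $F\in\mathcal O_v$. For large $k$ we may use (\ref{bromwich}) with $\kappa=2/r_k$ for both sections. This gives
$$|\varphi^{(k+1)}_{F,\theta}(\zeta)-\varphi^{(k)}_{F,\theta}(\zeta)|\le C_F2^{-k}\qquad\text{for }|\zeta|\le\rho R_k/4,$$
with $C_F$ independent of $k$ and $\theta$. The $\varphi_F^{(k)}$ are holomorphic on $\Omega$, and we see that they converge uniformly on its bounded subsets, together with their boundary values.

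In particular, their Taylor coefficients at $0$ converge. So the $\tilde s^{(k)}$ converge coefficientwise to a series $\tilde s$, and the limit of $\varphi_F^{(k)}$ extends $\mathcal B(F(t,\tilde s))$. The operator $D_\omega$ is the same for $a^{(k)}$ and for $a$ once $R_k>|\omega|$. The finite relations (\ref{jump}) thus pass to the limit, and $\tilde s$ realizes $a$. Proposition \ref{endless} completes the proof.
\end{proof}

\section{Contours and gluing}

\subsection{Proof of Lemma \ref{contour}}

After a rotation, $\theta'$ and $\theta''$ have the angles $-\varepsilon$ and $\varepsilon$. Every $\gamma\in M_V$ then satisfies $\Re Z(\gamma)\ge R\cos\varepsilon$. Fix a large real $w_0$, and consider the half-lines, oriented outwards,
$$I=w_0+\R_{\ge0},\qquad I^\pm_\theta=w_0\pm ie^{-i\theta}\R_{\ge0}.$$
Let $\theta'\le\theta\le\theta''$, and let $\zeta$ lie on the ray of $\theta$, with $|\zeta|<R\cos\varepsilon$. By (\ref{bromwich}),
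$$2\pi i\,\varphi_{F,\theta}(\zeta)=\int_{I^+_\theta}e^{\zeta w}f_\theta\,dw-\int_{I^-_\theta}e^{\zeta w}f_\theta\,dw.$$

Suppose that $w$ lies in the angle between $I$ and $I_\theta^+$. Both $f_\theta$ and $f_{\theta'}$ are defined there. For each exponent $\gamma$ of $g_{\theta\theta'}$ we have
$$\Re\big((Z(\gamma)-\zeta)(w-w_0)\big)\ge0 .$$
This holds on $I$ because $\Re Z(\gamma)\ge|\zeta|$, on $I^+_\theta$ because $-\varepsilon\le\arg Z(\gamma)\le\theta$, and in between by linearity. Let $c_\gamma$ be the coefficients of $g_{\theta\theta'}$, and let $B$ bound $s_{\theta'}$. Proposition \ref{half} gives
$$|e^{\zeta w}|\,\|s_\theta(w)-s_{\theta'}(w)\|\le|e^{\zeta w_0}|\sum_\gamma\|c_\gamma\|\,e^{B\|\gamma\|}\,|e^{-Z(\gamma)w_0}|,$$
which is finite by Corollary \ref{uniform}. Thus $e^{\zeta w}(f_\theta-f_{\theta'})=O(|w|^{-2})$ in this angle, and its integral can be moved from $I^+_\theta$ to $I$.

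Between $I_\theta^+$ and $I_{\theta'}^+$, the function $f_{\theta'}$ is defined and $\Re(\zeta(w-w_0))\le0$. So the integral of $e^{\zeta w}f_{\theta'}$ can be moved from $I^+_\theta$ to $I^+_{\theta'}$. Altogether,
$$\int_{I^+_\theta}e^{\zeta w}f_\theta\,dw=\int_{I^+_{\theta'}}e^{\zeta w}f_{\theta'}\,dw+\int_Ie^{\zeta w}(f_\theta-f_{\theta'})\,dw .$$
The symmetric argument applies to $I^-_\theta$, with $\theta''$ in place of $\theta'$. Subtracting, we get
\begin{multline*}
2\pi i\,\varphi_{F,\theta}(\zeta)=\int_{I^+_{\theta'}}e^{\zeta w}f_{\theta'}\,dw-\int_{I^-_{\theta''}}e^{\zeta w}f_{\theta''}\,dw\\
+\int_Ie^{\zeta w}(f_{\theta''}-f_{\theta'})\,dw .
\end{multline*}
The right-hand side no longer involves $\theta$. By the same estimates, its three integrands are $O(|w|^{-2})$ uniformly for $\zeta\in\overline V$ with $|\zeta|<R\cos\varepsilon$. It is therefore continuous on this set and holomorphic in its interior. \qed

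\subsection{Proof of Lemma \ref{deform}}

By Corollary \ref{uniform}, the same sectors $V_j$ serve for both data. Choose $m$ and $K$ valid for both. Below, constants $C$ do not depend on $r$.

Let $g=g_V^{\pm1}$, and let $g'$ be the corresponding map for $a'$. Their coefficients of $x^\gamma$ agree unless $\gamma$ is a sum of elements $\gamma_i$ of the two supports, lying over $V$, with $|Z(\gamma_i)|\ge R$ for some $i$. In that case we can take $\mu\ge R$ in (\ref{term}). For bounded $u$ and large $\delta=\delta_V(w)$, it follows that
\begin{equation}\label{compare}
\|g'^{\,w}(u)-g^w(u)\|\le Ce^{-R\delta},\qquad\|\partial_u(g'^{\,w}-\id)\|\le Ce^{-m\delta}.
\end{equation}
The second bound comes from (\ref{small}) and Cauchy's inequality.

We first solve the linear gluing problem. Let $E$ be the Banach space of families $b=(b_j)$ of bounded holomorphic maps $S_j\to\C^n$ tending to $0$ at the origin, with the sup norm. Let $E'$ be the space of families $\eta=(\eta_j)$ of holomorphic maps $S_j\cap S_{j+1}\to\C^n$ with finite norm
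$$\|\eta\|=\sup_{j,t}\frac r{|t|}\|\eta_j(t)\|.$$
Take a smooth partition of unity $(\chi_j)$, depending only on $\arg t$ and subordinate to $(S_j)$. Extending by zero, put $\tilde b_j=\chi_{j-1}\eta_{j-1}-\chi_{j+1}\eta_j$ on $S_j$. Then $\tilde b_{j+1}-\tilde b_j=\eta_j$. So the $\partial\tilde b_j/\partial\bar t$ define a single function on the punctured disc, bounded by $C\|\eta\|/r$. Its convolution $\Psi$ with $1/(\pi t)$ is continuous and bounded by $C\|\eta\|$. The formula
$$(\Lambda\eta)_j=\tilde b_j-\Psi+\Psi(0)$$
thus defines a linear map $\Lambda:E'\to E$, of norm at most $C$, such that $(\Lambda\eta)_{j+1}-(\Lambda\eta)_j=\eta_j$.

For $b$ in the unit ball of $E$, put
$$Q(b)_j=(g'^{\,1/t}_{V_j}-\id)(s_j+b_j)-(g^{1/t}_{V_j}-\id)(s_j).$$
If $b=\Lambda Q(b)$, then $s'_j=s_j+b_j$ is a section through $v$ for $a'$. On $S_j\cap S_{j+1}$ we have $\delta_{V_j}(1/t)\ge\rho/|t|$. For $c>0$, the function $y\mapsto e^{-c/y}/y$ increases on $(0,c)$. Hence, for small $r$, (\ref{compare}) shows that $\|Q(0)\|\le Ce^{-\rho R/r}$ and that $Q$ has Lipschitz constant at most $Ce^{-\rho m/r}$. So $\Lambda Q$ is a contraction of the unit ball, and its fixed point satisfies $\|b\|\le Ce^{-\rho R/r}$.

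Finally, the $s'_j$ are bounded independently of $r$. By Proposition \ref{half}, both $s_\theta$ and $s'_\theta$ are defined for $\Re(e^{i\theta}w)>1/r$ when $r$ is small. There they are given by (\ref{extend}), with $\delta_V(w)\ge\rho/r$. The bounds (\ref{compare}) and the bound on $b$ give $\|s'_\theta-s_\theta\|\le Ce^{-\rho R/r}$. \qed

\end{document}
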